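\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}

\title[Base point freeness in any dimension]{Base point freeness for rank one foliations in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
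We show that the base point free theorem holds for every log canonical foliated pair of rank one on a normal projective variety, with no restriction on the dimension or the singularities of the variety. In the same generality, we obtain the contraction theorem and the existence and termination of flips.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The base point free theorem is the step of the Minimal Model Program (MMP) which turns numerical information into morphisms. Its classical proof rests on vanishing and Bertini theorems, and neither is available for foliations.

\medskip

Cascini and Spicer \cite[Theorem 1.1]{CS25c} proved it for log canonical rank one pairs $(\F,A+B)$, with $A$ ample, on $\Q$-factorial klt threefolds. On the same threefolds, Li \cite[Theorem 1.3]{Li25} allowed real coefficients and required only $(\F,B)$ to be log canonical. We remove the assumptions on the variety (see \cite{LMX25} for algebraically integrable foliations on klt varieties, and \cite{ST26} for rank one foliations on log homogeneous varieties):

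\begin{theorem}[= Theorems \ref{t_bpf} and \ref{t_tame}]\label{t_main1}
Let $(\F,B)$ be a log canonical foliated pair of rank one on a normal projective variety $X$. Let $A$ be an ample $\Q$-divisor such that $K_\F+B+A$ is nef.

Then $K_\F+B+A$ is semi-ample.
\end{theorem}

Neither $K_X$ nor $K_\F$ is assumed to be $\Q$-Cartier, and the result extends to $\R$-divisors (Corollary \ref{c_real}). It is false if $A$ is only nef and big, since $K_\F$ may be nef and big without being semi-ample \cite[Theorem 5.3]{CMS26}.

The proof also gives the whole MMP (see \cite{CS25b,Li25} for $\Q$-factorial klt threefolds, and \cite{McQ24} for smooth Deligne--Mumford stacks of any dimension). Let $\Sigma(\F)$ be the locus where either $K_\F$ is not $\Q$-Cartier, or a vector field generating $\F$ on the index one cover vanishes.

\begin{theorem}[= Theorems \ref{t_mmp} and \ref{t_tame}]\label{t_main2}
Let $(\F,B)$ be a log canonical foliated pair of rank one on a normal projective variety $X$.

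Then the following hold.
\begin{enumerate}
\item Every $(K_\F+B)$-negative extremal ray has a contraction $\varphi\colon X\to Y$ onto a projective variety.
\item If $\varphi$ is birational, then $\bigoplus_{m\ge0}\varphi_*\cO_X(\lfloor m(K_\F+B)\rfloor)$ is finitely generated. Its Proj $X^+$ is small over $Y$, and the induced pair on $X^+$ is log canonical.
\item The length of any sequence of such steps $X\dashrightarrow X^+$ is at most the number of connected components of $\Sigma(\F)$. Thus, every MMP ends with a minimal model or a Mori fibre space.
\item For every ample $\Q$-divisor $A$, the section ring of $K_\F+B+A$ is finitely generated.
\end{enumerate}
\end{theorem}

The geometric picture behind the proof is due to McQuillan \cite{McQ24}. On a smooth stack, he showed that extremal subvarieties are weighted projective cones over the singular locus, and that each flip removes a component of that locus. To work on a variety with arbitrary singularities, we construct a circle action near the vertex of the cone and complete the nearby leaves to an auxiliary family of Riemann spheres. Normality alone then produces the functions and sections that we need. Our use of Wronskians is a variant of the algebraisation arguments of \cite{BM16,Bos01}.

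\section{Preliminary Results}

\subsection{Notations}
The ground field is $\CC$ and our terminology follows \cite{KM98}. The results are clear for curves, so we assume $\dim X\ge2$. A $\Q$-Cartier divisor is {\bf $\Q$-effective on} a subvariety $V$ if a multiple has a non-zero section on the normalisation of $V$. This may be checked after a generically finite surjective pull-back. We often use that a derivation of a variety lifts to its normalisation \cite{Sei66}, and preserves the minimal primes of any ideal which it preserves.

A {\bf rank one foliated pair} $(\F,B)$ on a normal variety $X$ consists of a saturated subsheaf $T_\F\simeq\cO_X(-K_\F)$ of $T_X$ and a $\Q$-divisor $B\ge0$ with $K_\F+B$ $\Q$-Cartier. It is {\bf log canonical} if $a(E,\F,B)\ge-\epsilon(E)$ for all prime divisors $E$ on or over $X$. Here $\epsilon(E)=0$ if $E$ is invariant, and $\epsilon(E)=1$ otherwise.

Suppose that $K_\F$ is $\Q$-Cartier at $x$, of index $r$. The {\bf chart} at $x$ is the germ $(W,o)$ of the index one cover. Thus $X=W/G$ near $x$, where $G$ is cyclic of order $r$ and acts freely in codimension one. On $W$, the foliation is generated by a vector field $\partial$ on which $G$ acts by a faithful character. We call $x$ {\bf singular} if $\partial$ preserves the maximal ideal $\fm$ of $o$, and {\bf regular} otherwise. These words always refer to $\F$, and not to $X$. The points which are not regular, including those where $K_\F$ is not $\Q$-Cartier, form the closed set $\Sigma=\Sigma(\F)$. It has codimension at least two.

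At a regular point, choose a $G$-eigenfunction $t\in\fm$ such that $\partial t$ is a unit. The flow of $\partial/\partial(t)$ gives an analytic isomorphism
\[
W\simeq\DD\times T,
\]
where $\DD$ is a disc with coordinate $t$, $T$ is normal, and $\partial_t$ generates the foliation. The group $G$ acts faithfully on each factor. The images of the discs glue to {\bf leaves}, which partition $X\setminus\Sigma$. An {\bf invariant curve} is a curve which is the closure of a leaf.

For a $\Q$-Cartier $\Q$-divisor $D\ge0$ and a regular point $x$, let $\mu_x(D)\in[0,\infty]$ be the multiplicity at $o$ of the pull-back of $D$ to the disc through $o$. If $g$ is an equation of $mD$, then $m\mu_x(D)$ is the least $n$ such that $\partial^ng(o)\ne0$. In particular, $\mu_x(D)$ is Zariski upper semi-continuous in $x$.

Let $C$ be an invariant curve along which $K_\F$ is $\Q$-Cartier, with normalisation $\tilde C$. Restricting $\partial$ to the branches over $C$ gives
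\begin{equation}\label{e_degree}
K_\F|_{\tilde C}\sim_\Q K_{\tilde C}+\Theta_C.
\end{equation}
The coefficient of $\Theta_C$ is $1-1/r$ at a regular point of index $r$. Over a singular point it is $1+(\ell-1)/e$, where $e$ is the ramification index over $\tilde C$ of a normalised branch in the chart, and $\ell\ge1$ is the vanishing order of $\partial$ on that branch.

\subsection{Singularities}
The first lemma is essentially known (cf. \cite{MP13,CS25b}).

\begin{lemma}\label{l_lc}
Let $(\F,B)$ be log canonical of rank one, with $K_\F$ $\Q$-Cartier at $x$.
\begin{enumerate}
\item If $x$ is singular, then $x\notin\Supp B$, the action of $\partial$ on $\fm/\fm^2$ is not nilpotent, and $x$ is the centre of a divisor $E$ with $a(E,\F,B)=-\epsilon(E)$.
\item If $x$ is regular, then $\mu_x(B)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a divisorial valuation $v=\operatorname{ord}_E$ over $W$, put $v(\partial)=\min_f(v(\partial f)-v(f))$, where $f$ runs over the non-zero rational functions. At the generic point of $E$ one computes
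\[
a(E,\F,B)+\epsilon(E)=-v(\partial)-v(B).
\]
Under a finite cover this number is multiplied by the ramification index. Hence log canonicity means that $v(\partial)+v(B)\le0$ for all $v$.

Let $(I_k)_{k\in\mathbb Z}$ be a finitely generated filtration of $\cO_{W,o}$, with $I_k$ trivial for $k\le0$ and $\fm$-primary for $k>0$. Suppose that $\partial I_k\subset I_{k+c}$ for all $k$. Then $s^{-c}\partial$ is a derivation of the normalisation of $\bigoplus I_ks^{-k}$, and it preserves the minimal primes over $(s)$. Such a prime defines a multiple $v$ of a divisorial valuation centred at $o$, with $v(I_k)\ge k$ and $v(\partial)\ge c$.

If $x$ is singular, we take $I_k=\fm^k$ and $c=0$, and obtain $v(\partial)=v(B)=0$. If $\partial$ were nilpotent on $\fm/\fm^2$, there would be generators $f_1,\dots,f_N$ of $\fm$ with $\partial f_i\in(f_{i+1},\dots,f_N)+\fm^2$. Giving $f_i$ weight $N+i$ defines a filtration with $c=1$, a contradiction.

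If $x$ is regular and $\mu_x(B)>1$, choose $m$ such that $mB$ is Cartier. Give $t$ weight $1$ and the maximal ideal of $T$ weight $m+1$. Then $c=-1$ and the equation of $mB$ lies in $I_{m+1}$. Thus $v(\partial)+v(B)\ge1/m$, a contradiction.
\end{proof}

\begin{lemma}\label{l_leading}
Assume that $K_\F$ is $\Q$-Cartier. Let $V$ be a subvariety not contained in $\Sigma$, and let $D\ge0$ be a $\Q$-Cartier $\Q$-divisor. Suppose that $\mu=\min\{\mu_x(D)\mid x\in V\setminus\Sigma\}$ is finite.

Then a multiple of $D+\mu K_\F$ has a section on $V$ which vanishes at a regular point $x$ if and only if $\mu_x(D)>\mu$.
\end{lemma}

\begin{proof}
We may assume that $D$ is Cartier, with local equation $g$. In any chart, $g,\partial g,\dots,\partial^{\mu-1}g$ vanish over $V$. Hence multiplying $g$ and $\partial$ by units $u$ and $u'$ multiplies the restriction of $\partial^\mu g$ by $u(u')^\mu$. A sufficiently divisible power of this restriction is $G$-invariant and defines the section.
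\end{proof}

We call a log canonical rank one pair $(\F,B)$ on a normal projective variety $X$ {\bf tame} if $\bigoplus_{m\ge0}\cO_X(mK_\F)$ is finitely generated. This is automatic if $K_\F$ is $\Q$-Cartier, and we will see in Theorem \ref{t_tame} that it always holds.

For a tame pair, let $\beta\colon X'\to X$ be the Proj of this algebra and let $(\F',B')$ be the induced pair. By \cite[Lemma 6.2]{KM98}, $\beta$ is small, $K_{\F'}$ is $\Q$-Cartier and $\beta$-ample, and $\beta$ is an isomorphism exactly where $K_\F$ is $\Q$-Cartier. Moreover, $K_{\F'}+B'=\beta^*(K_\F+B)$. We often omit $\beta^*$.

\begin{lemma}\label{l_tame}
Let $(\F,B)$ be tame.
\begin{enumerate}
\item Every $x\in\Exc\beta$ is regular for $\F'$, and $\mu_x(B')=1$. In particular, $\Exc\beta$ contains no leaf, so $\beta$ identifies the invariant curves of $X'$ and of $X$.
\item $K_\F+B$ is nef on $\Sigma$.
\item If $C$ is an invariant curve with $(K_\F+B)\cdot C<0$, then $C$ is rational, $(K_\F+B)\cdot C\ge-2$, $K_{\F'}\cdot C<0$, and at most one point of $\tilde C$ lies over $\Sigma$.
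\end{enumerate}
\end{lemma}

\begin{proof}
(1) A contracted curve $V$ has $B'\cdot V<0$. So it lies in $\Supp B'$ and consists of regular points, by Lemma \ref{l_lc}. If $\mu\le1$ is the minimum of $\mu_x(B')$ on $V$, then Lemma \ref{l_leading} gives
\[
0\le(B'+\mu K_{\F'})\cdot V=(\mu-1)K_{\F'}\cdot V.
\]
Thus $\mu=1$.

(2) A curve in $\Sigma$ is the image of a curve $V\subset X'$ which either lies in $\Exc\beta$ or consists of singular points. In the first case, apply (1) and Lemma \ref{l_leading}. In the second case $V$ is disjoint from $B'$, and we argue as in \cite[\S 4.1]{BM16}. Over $V$, the Lie derivative along $\partial$ is a linear endomorphism of the restriction of $\Omega^1_W$, and it is not nilpotent. The $j$-th coefficient of its characteristic polynomial at the generic point is integral and transforms as a section of $jK_{\F'}$. Hence $K_{\F'}$ is $\Q$-effective on $V$.

(3) On $X'$, the divisor $\Theta_C+B'|_{\tilde C}$ is effective and has coefficient at least one at each point over $\Sigma$. The claim follows from \eqref{e_degree}.
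\end{proof}

\subsection{Two positivity results}

\begin{lemma}\label{l_wronskian}
Let $(\F,B)$ be tame and let $L$ be an ample $\Q$-divisor on $X$. Let $V\subset X'$ be a subvariety of positive dimension, not contained in $\Exc\beta$, on which $K_\F+B+L$ is not big.

Then every regular point $x\in V$ lies on an invariant curve $C$ with $L\cdot C\le2$.
\end{lemma}

\begin{proof}
Suppose not. The Zariski closure of the image in $X$ of the germ of the leaf at $x$ then has dimension at least two, or is a curve of $L$-degree greater than two. So for some $m$ there are $s_0,\dots,s_k\in H^0(X,mL)$, with $k>2m$, which are linearly independent on this germ. The Wronskians $\det(\partial^is_j)_{0\le i,j\le k}$ in the charts glue to a section of
\[
(k+1)\left(mL+\tfrac k2K_{\F'}\right)
\]
which is not identically zero on the germ. By Lemma \ref{l_leading}, $L+\lambda K_{\F'}$ is $\Q$-effective on $V$ for some $\lambda\ge k/2m>1$. Likewise, $B'+\mu K_{\F'}$ is $\Q$-effective on $V$ for some $\mu\in[0,1]$. Put $c=(1-\mu)/\lambda<1$. Then
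\[
K_{\F'}+B'+L=(B'+\mu K_{\F'})+c(L+\lambda K_{\F'})+(1-c)L
\]
is big on $V$, a contradiction.
\end{proof}

\begin{lemma}\label{l_family}
Let $\F$ be a rank one foliation on a normal projective variety $X$, with $K_\F$ $\Q$-Cartier. Let $q\colon U\to Z$ be a surjective morphism of normal projective varieties, and let $p\colon U\to X$ be a morphism such that $(p,q)$ is finite. Assume that $p$ identifies the general fibre of $q$ with the normalisation of a rational invariant curve $C$. Let $D\ge0$ be a $\Q$-Cartier $\Q$-divisor on $U$, write $\Theta_C+D|_{\tilde C}=\sum c_iy_i$, and suppose that $\sum\min\{1,c_i\}\ge2$.

Then $p^*K_\F+D$ is $\Q$-effective.
\end{lemma}

\begin{proof}
For a chart $W$, the vector field $(\partial,0)$ on $W\times Z$ lifts to the normalisation of $U\times_XW$. It kills the functions on $Z$, so it preserves every vertical prime divisor. Thus, if $h$ is a rational function on $U$ which is not constant on the fibres, a power of $\partial h/h$ is a rational section of a multiple of $p^*K_\F$ with no vertical poles. The resulting $\Q$-divisor $D_h\sim_\Q p^*K_\F$ restricts to $\Theta_C+\operatorname{div}(dh/h)$ on the general fibre.

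After a finite base change, the points $y_i$ are cut out by rational sections of $q$. For $i<j$, choose $h_{ij}$ with divisor $y_i-y_j$ on the generic fibre. A vector with entries in $[0,1]$ and sum two is a convex combination of the vectors $e_i+e_j$, $i<j$. So there are rational numbers $\lambda_{ij}\ge0$, with sum one, such that $\sum\lambda_{ij}(y_i+y_j)\le\sum c_iy_i$. Then $\sum\lambda_{ij}D_{h_{ij}}+D\ge0$.
\end{proof}

\section{Neighbourhoods of the trivial curves}

Throughout this section and the next, $(\F,B)$ is tame, $A$ is an ample $\Q$-divisor and $H=K_\F+B+A$ is nef. By Lemma \ref{l_tame}, $H$ is ample on $\Sigma$.

Let $\cC$ be the set of invariant curves $C$ with $H\cdot C=0$. Lemma \ref{l_tame}(3) applies to these curves, and $A\cdot C\le2$. Call two points equivalent if they are equal or joined by a chain of curves of $\cC$. Distinct invariant curves meet only in $\Sigma$, so an equivalence {\bf class} is one of the following:
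\begin{itemize}
\item a point;
\item a curve of $\cC$ disjoint from $\Sigma$, which we call a {\bf regular curve};
\item the union $\Phi_P$ of the curves of $\cC$ through a point $P\in\Sigma$.
\end{itemize}

\begin{lemma}\label{l_classes}
\begin{enumerate}
\item Let $V\subset X'$ be a subvariety of positive dimension, not contained in $\Exc\beta$, on which $H$ is not big. Then every regular point of $V$ lies on a curve of $\cC$.
\item Every component of a limit of curves of $\cC$ belongs to $\cC$. In particular, the equivalence relation is closed.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{l_wronskian} to $L=A+NH$ for all $N\ge0$. For (2), the components of a limit cycle are $H$-trivial, so they are not contained in $\Sigma$. The product charts show that they are invariant. Since the curves of $\cC$ have bounded degree, limits are connected, and equivalent points are joined by at most two curves, the relation is closed.
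\end{proof}

The rest of the section is devoted to the following local statement. Neighbourhoods are taken in the Euclidean topology.

\begin{proposition}\label{p_local}
Let $\Phi$ be a class.
\begin{enumerate}
\item There are a neighbourhood $U$ of $\Phi$ on which a multiple of $H$ is trivial, and a holomorphic map $f\colon U\to\CC^N$ with $f^{-1}(0)=\Phi$.
\item Suppose that $H$ is big and $\Phi$ is not a point. Then $\Phi$ meets $\Sigma$, and near $\Phi$ we have $K_\F+B\sim_\Q cK_\F$ for some $c>0$. Moreover, $T_\F$ has a section $\theta$ near $\Phi$ such that $\exp(2\pi i\theta)=\mathrm{id}$. Its divisor of zeros meets $\Phi$ only at regular points, and in the charts at these points $\theta=(-t+O(t^2))\partial_t$ for a suitable choice of $t$.
\end{enumerate}
\end{proposition}

\subsection{A circle action}

\begin{lemma}\label{l_circle}
Let $P$ be a singular point on a curve $C\in\cC$, with chart $(W,o)$.

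Then the foliation on $W$ has a generator $\delta$ such that $e^{i\vartheta}\mapsto\exp(i\vartheta\delta)$ is a faithful action of the circle. Moreover, either $G$ is trivial, or $G=\{1,\iota\}$ and $\iota_*\delta=-\delta$.
\end{lemma}

\begin{proof}
By \eqref{e_degree}, $C\setminus P$ is an affine line with a coordinate $s$ such that $K_\F$ is Cartier at the points $s\ne0$. Let $a\ge1$ be the index at $s=0$. Let $\gamma\subset W$ be a branch over $C$, with parameter $u$, where $u^e=1/s$. Let $\ell$ be the vanishing order of $\partial$ on $\gamma$. Since $K_\F\cdot C=(\ell-1)/e-1/a<0$, we have
\[
\kappa:=a(\ell-1)/e<1.
\]
Let $\cO$ be the analytic local ring of $(W,o)$ and let $\fp$ be the ideal of $\gamma$. As $\widehat\cO$ is a domain, Chevalley's lemma \cite{Che43} shows that each $\fm^k$ contains some symbolic power $\fp^{(n)}$.

\medskip

{\bf Step 1: $\ell=1$.} Suppose that $\ell\ge2$, so that $\kappa>0$. Let $\mathcal V$ be the conormal space of $C$ at its generic point, with the connection induced by $\F$. Put $t=s^{1/a}$. The conormal bundles in the product charts along $C\setminus P$ define a $\CC[t]$-lattice $\Lambda\subset\mathcal V\otimes\CC(t)$ which is stable under $\partial_t$.

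Extend scalars to the field of Puiseux series in $1/t$. The ideal $\fp$ generates a $\partial$-stable lattice over its valuation ring. Fix a basis of this lattice, and let the degree of a vector be the largest degree in $t$ of its coordinates. Then $\partial$ does not increase degrees, and $\partial$ is a unit times $t^{1-\kappa}\partial_t$. Hence $\partial_t$ lowers degrees by at least $1-\kappa>0$. Degrees are bounded below on $\Lambda\setminus0$, so $\partial_t$ is locally nilpotent on $\Lambda$. It follows that $\Lambda$ has a basis of flat vectors.

The $\cO/\fp$-module $M_j=\fp^{(j)}/\fp^{(j+1)}$ is torsion free. After extending scalars it is a quotient of $\operatorname{Sym}^j\mathcal V$, so it is spanned by flat vectors. Since $\partial$ lowers the degree of a scalar by at least $\kappa$, we have $\partial^Nv\to0$ for each $v\in M_j$. Thus $\partial$ is nilpotent on each $M_j/\fm^2M_j$. As $\fp^{(n)}\subset\fm^2$ for some $n$, it is nilpotent on $\cO/\fm^2$. This contradicts Lemma \ref{l_lc}.

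\medskip

{\bf Step 2: construction of $\delta$.} After rescaling $\partial$ and changing $u$, we have $\partial|_\gamma=u\partial_u$. The automorphism $\Psi=\exp(2\pi ia\partial)$ of $(W,o)$ fixes $\gamma$ pointwise. Let $w\in\gamma\setminus o$ be close to $o$. The trajectory from $w$ to $\Psi(w)$ projects to a loop in $C\setminus P$ which winds $ae$ times around $s=0$, so its holonomy is trivial. Hence, near $w$, we have $\Psi=\exp(\tau\partial)$ for a holomorphic function $\tau$ with $\partial\tau=0$ and $\tau|_\gamma=0$.

It follows that $\Psi^*$ is unipotent on $\cO/\fp^{(n)}$, with logarithm given near $w$ by $\tau\partial$. In particular, $\Psi^*$ is unipotent on every $\cO/\fm^k$. Let $\partial=\delta+\nu$ be the Jordan decomposition on $\widehat\cO$, with $\delta$ semi-simple. We obtain
\[
\exp(2\pi ia\delta)=\mathrm{id},\qquad\log\Psi^*=2\pi ia\nu,\qquad\nu(f)\,\partial g=\nu(g)\,\partial f
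\]
for all $f,g\in\cO$. The ideal $J$ generated by $\partial\fm$ has height at least two and $\widehat\cO$ is normal, so $\nu=h\partial$ with $h\in\widehat\cO$. We have $h(o)=0$ because $\partial$ is not nilpotent, and $\partial h=0$ because $[\partial,\nu]=0$.

Thus $h$ is a formal solution, vanishing at $o$, of the analytic equation $\Psi(w)=\exp(2\pi ia\,h(w)\partial)(w)$. There is only one such solution. Indeed, pick $f\in\fm$ with $\partial f\notin\fm J$. If $h'$ is another solution, then subtracting the two Taylor expansions of $f\circ\Psi$ gives $(h-h')(\partial f+f')=0$ with $f'\in\fm J\widehat\cO$, and so $h=h'$. Formal solutions of analytic equations can be approximated by convergent ones \cite{Art68}. Hence $h$ converges, and $\delta=(1-h)\partial$ is a holomorphic generator. A rational multiple of it defines a faithful circle action.

By uniqueness of the Jordan decomposition, $G$ acts on $\delta$ by a faithful character. This character permutes the eigenvalues of $\delta$ on $\fm/\fm^2$, which are integers, not all zero. So its values are $\pm1$.
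\end{proof}

We keep this set-up until the end of Lemma \ref{l_extension}. Embed $W$ by eigenfunctions $(y,z,x)$ of $\delta$, where the tuples $y$, $z$ and $x$ have positive, zero and negative weights respectively. If $G\ne1$, we take $x=\iota^*y$ and let $\iota$ act diagonally on $z$. After rescaling the coordinates, $W$ is a closed subspace of $\{|y|,|z|,|x|<2\}$, as small as we wish. We write $\zeta\cdot w$ for the linear action of $\CC^*$. A trajectory starting in $W$ remains in $W$ while it stays in this product of balls. Put
\[
W^+=W\cap\{x=z=0\},\qquad W^-=W\cap\{y=z=0\}.
\]
On a normalised branch at $o$ over an invariant curve, $\delta$ is a non-zero multiple of $u\partial_u$ for a suitable $u$. So the branch lies in $W^+$ or in $W^-$. We choose the sign of $\delta$ so that $\gamma\subset W^+$, and we set
\[
\cK=W^+\cap\{|y|=1\},\qquad\widehat\cK=W^+\cap\{|y|\le1\}.
\]
The set $W\cap\{|y|>|x|\}$ embeds in $X$, and we identify it with its image.

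\begin{lemma}\label{l_hartogs}
Let $g$ be holomorphic near $\cK$. Suppose that, for every $w$ near $\cK$, the function $\zeta\mapsto g(\zeta\cdot w)$ extends holomorphically to the unit disc.

Then $g$ extends to a neighbourhood of $\widehat\cK$, compatibly with these extensions. In particular, $\cK$ is connected.
\end{lemma}

\begin{proof}
A point near $\widehat\cK$ with $y\ne0$ can be written as $\zeta\cdot w$, with $w$ near $\cK$ and $|\zeta|$ at most slightly larger than one. This defines $g$ away from $\{y=0\}$. It is holomorphic by Cauchy's formula and bounded by the maximum principle, so it extends because $W$ is normal. If $g$ is locally constant near $\cK$, then $g(w)=g(o)$ for all $w\in\cK$. This gives the last claim.
\end{proof}

\subsection{A family of spheres}
Suppose that $w\in\cK$ lies on a curve $C_w\in\cC$. Since $C_w$ has only one branch at $P$, the complement in $C_w$ of the image of $\{\zeta\cdot w\mid|\zeta|<1\}$ is a closed disc $\DD_w$ consisting of regular points.

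\begin{lemma}\label{l_spheres}
Every $w\in\cK$ lies on a curve $C_w\in\cC$, and these curves are numerically proportional. For a small transversal $T\subset W$ through $w$, there is a family $\cP\simeq\PP^1\times T$ over $T$ with the following properties.
\begin{enumerate}
\item $\cP$ is the union of open sets $\cP^{\rm in}=\{|\zeta|<1+\eta\}\times T$ and $\cP^{\rm out}$, which meet in the collar $\{1-\eta<|\zeta|<1+\eta\}\times T$.
\item There is a map $\rho$ from $\cP^{\rm out}$ onto a neighbourhood of $\DD_w$, which is an open subset of an index one cover of $K_\F$. It sends fibres into leaves, and $\rho(\zeta,\tau)=\zeta\cdot\tau$ on the collar.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume first that $w$ lies on a curve of $\cC$. All points of $\DD_w$ have index one, except possibly one interior point $Q$ of index $a$. A slightly larger open disc has a Stein neighbourhood \cite{Siu76}, so $aK_\F$ is trivial near $\DD_w$. Let $\rho$ be the corresponding cyclic cover. The preimage $\tilde\DD$ of $\DD_w$ is a closed disc, along which the foliation is locally a product. Lift $T$ through a point $\tilde w$ of its boundary. As $\tilde\DD$ is simply connected, the projection to $T$ along the leaves extends to a neighbourhood of $\tilde\DD$.

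Lift $\delta$ near the boundary of $\tilde\DD$. Then $\exp(2\pi i\delta)$ is a deck transformation which preserves the fibres over $T$. It is trivial, because the deck group acts faithfully on the transversal at $Q$. So the circle action lifts. An element of the circle fixing $\tilde w$ acts near $\tilde w$ by translations along the leaves. Having finite order, it acts trivially, so it is the identity. Hence $(\zeta,\tau)\mapsto\zeta\cdot\tau$ identifies the collar with a neighbourhood of the boundary of $\tilde\DD$. Gluing in $\cP^{\rm in}$ and shrinking $T$ gives a smooth proper family with central fibre $\PP^1$, which is therefore trivial.

For $\tau\in T\cap W^+$, the formula $\zeta\cdot\tau$ extends $\rho$ to the whole sphere $\cP_\tau$. This gives a continuous family of invariant rational curves, numerically proportional to $C_w$. Thus the set of $w\in\cK$ lying on a curve of $\cC$ is open. It is non-empty, and it is closed by Lemma \ref{l_classes}(2). We conclude since $\cK$ is connected.
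\end{proof}

We say that a section defined near $\widehat\cK$ {\bf extends outwards} if it agrees near $\cK$ with a section defined on a neighbourhood of $\bigcup_{w\in\cK}\DD_w$ in $X$. The next lemma is a Wiener--Hopf factorisation along the orbits.

\begin{lemma}\label{l_extension}
Let $\cM$ be either a line bundle on $X$ of degree zero on the curves $C_w$, with a generator $s$ on $W$, or the sheaf $T_\F$, with $s=\delta$. Let $f$ be an eigenfunction on $W$ of weight $-b\le0$.

Then there is a holomorphic function $g$ near $\widehat\cK$, with $g(o)=1$, such that $gfs$ extends outwards. Moreover:
\begin{enumerate}
\item if $\cM=\cO_X$, $s=1$ and $b=0$, then $g=1$ and the extension is constant along the leaves;
\item if $\cM$ is a line bundle of degree zero and $f=1$, then $g$ and the extension vanish nowhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Glue the reflexive pull-back of $\cM$ on $\cP^{\rm out}$ to the trivial bundle on $\cP^{\rm in}$, by declaring $\zeta^{-b}s$ to be a generator on $\cP^{\rm in}$. The resulting line bundle has degree $d=b$ on the fibres in the first case. In the second case it has degree $d=b+1$, because $\delta=\zeta\partial_\zeta$. So it has a unique section which is equal to $g\zeta^{-b}s$ on $\cP^{\rm in}$, with
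\[
g\equiv1\pmod{\zeta^{d+1}}.
\]
If $d=0$, this section vanishes nowhere. Since $f(\zeta\cdot\tau)=\zeta^{-b}f(\tau)$, the section $gfs$ extends from the collar to $\cP^{\rm out}$.

For general $\tau$, the map $\rho$ embeds the outer part of $\cP_\tau$ as the disc in the leaf which lies on the outer side of the circle through $\tau$. The conditions which determine $g$ on this sphere are unchanged if $\zeta$ is rescaled. Hence $g(\zeta,\tau)$ depends only on the point $\zeta\cdot\tau$, and not on $\tau$, $T$ or $w$. By continuity this holds for all $\tau$. So $g$ is a holomorphic function near $\cK$, and Lemma \ref{l_hartogs} extends it near $\widehat\cK$, with $g(o)=1$.

The extension of $gfs$ is invariant under the deck group on the collar, hence everywhere. So it descends to a neighbourhood of $\DD_w$. The discs $\DD_w$ vary continuously, and any two are equal or disjoint. For $w'$ near $w$, the sections attached to $w$ and $w'$ agree along $\DD_{w'}$ by the identity principle. Thus they define a section of the sheaf $\cM$ over the compact set $\bigcup\DD_w$, and hence over a neighbourhood of it. Claims (1) and (2) follow from the construction.
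\end{proof}

\subsection{Proof of Proposition \ref{p_local}}
There is nothing to prove if $\Phi$ is a point. We distinguish four cases. In all but the first we will find an open set covered by $H$-trivial curves, so that $H$ is not big and only (1) has to be proved.

In Cases 1 and 2 we use the notation above. Let $f_1,\dots,f_k$ generate the algebra of polynomials in $(y,z,x)$ which are invariant under the circle and $G$, with $f_i(0)=0$. Their common zero set in $W$ is $W^+\cup W^-$.

\medskip

{\bf Case 1: $\Phi=\Phi_P$, $P$ is singular, and no curve of $\cC$ has a branch in $W^-$.}
Then $G$ is trivial and $\Phi=\bigcup_{w\in\cK}C_w$. So a section which extends outwards is defined near $\Phi$. By Lemma \ref{l_extension}(2), every line bundle of degree zero on the curves $C_w$ is trivial near $\Phi$. This applies to a multiple of $H$. The functions $f_i$ extend and are constant along the leaves, and suitable unit multiples of the coordinates $x_j$ extend as well. Near $P$, the common zero set of all these functions is $W^+$. Near $\Phi\setminus P$, the $f_i$ alone cut out $\Phi$. This proves (1).

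Both $K_\F+B$ and $K_\F$ are $\Q$-Cartier near $\Phi$ and negative on the curves $C_w$. So $K_\F+B-cK_\F$ has degree zero on them for some $c>0$. Lemma \ref{l_extension} only uses $\cM$ near $\Phi$, so a multiple of this divisor is trivial there.

Apply Lemma \ref{l_extension} to $T_\F$ and $f=1$, and let $\theta=g\delta$. It generates $T_\F$ at $P$. On each sphere $\cP_\tau$ it is a holomorphic vector field with a zero of eigenvalue $1$ at $\zeta=0$. Hence it has period $2\pi i$ and exactly one other zero, which is simple with eigenvalue $-1$. Near each point $\zeta\ne0$ of the central sphere, $\cP$ is a chart of $X$. This gives the description of the zeros of $\theta$, and shows that $\exp(2\pi i\theta)$ is the identity near them. As $\Phi$ is compact and invariant, $\exp(2\pi i\theta)$ is defined on a connected neighbourhood of $\Phi$, and so it is the identity. This proves (2).

\medskip

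{\bf Case 2: $\Phi=\Phi_P$, $P$ is singular, and some curve of $\cC$ has a branch in $W^-$.}
The preceding lemmas now apply to both $\delta$ and $-\delta$. The $f_i$ extend to a connected neighbourhood $U$ of $\Phi$ and define a map $f$, constant along the leaves, with $f^{-1}(0)=\Phi$. After shrinking $U$, we may assume that $f$ is a proper map to a ball.

Let $mH$ be Cartier, with a generator $s$ at $P$. Let $w\in W$ be close to $o$, with $x(w)\ne0$ and $y(w)\ne0$. Its orbit is an annulus, which is capped at each end by an outer disc. So its leaf $C$ is a compact rational curve. By Lemma \ref{l_extension}(2), $s$ extends continuously and without zeros over both discs, so $H\cdot C=0$. In particular, $H$ is not big. Invariant polynomials separate closed orbits, so $C$ is a connected component of a fibre of $f$. It follows that $f_*\cO_U(mH)\ne0$, and so $mH$ has a non-zero section $\sigma$ on $U$.

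By Lemma \ref{l_classes}, every regular point near $\Phi$ lies on a curve of $\cC$ contained in $U$. On such a curve $\sigma$ vanishes everywhere or nowhere. So $\operatorname{div}\sigma$ is invariant near $\Phi$. The ideal of $\cO_{W,o}$ generated by $h=\sigma/s$ is therefore stable under the circle, and it is generated by a Fourier component $h_n$ of $h$. The weight $n$ is the winding number of $h$ on a general circle orbit. It is zero, since both $\sigma$ and $s$ extend without zeros over a disc bounded by that orbit.

The average $h_0$ is $G$-invariant, and it extends near $\Phi$ by Lemma \ref{l_extension}(1). The divisor of $\sigma/h_0$ is invariant and does not contain $P$. If it met a curve of $\Phi$, it would contain that curve, and hence $P$. Thus $\sigma/h_0$ trivialises $mH$ near $\Phi$.

\medskip

{\bf Case 3: $\Phi$ is a regular curve.}
More generally, let $C\subset X'$ be a curve of $\cC$ all of whose points are regular for $\F'$. The charts make $C$ an orbifold of Euler characteristic $-K_{\F'}\cdot C>0$. So its orbifold fundamental group is finite, and so is its holonomy group $G'\subset\operatorname{Aut}(T)$. The local groups inject into $G'$, so the holonomy cover of $C$ is $\PP^1$. As in the Reeb stability theorem (cf. \cite[Proposition 3.3]{CS25b}), the projection to $T$ extends to the corresponding cover of a neighbourhood of $C$, and is smooth and proper. Thus $C$ has a neighbourhood
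\begin{equation}\label{e_reeb}
(\PP^1\times T)/G',
\end{equation}
whose leaves are the images of the spheres. After shrinking $T$, a multiple of $H$ is trivial on $\PP^1\times T$. Taking a norm, a multiple is trivial on the quotient. The functions on $T/G'$ cut out $C$.

\medskip

{\bf Case 4: $\Phi=\Phi_P$ and $K_\F$ is not $\Q$-Cartier at $P$.}
Let $\Gamma=\beta^{-1}(P)$. By Lemma \ref{l_tame}, a curve of $\cC$ which meets $\Gamma$ consists of regular points of $\F'$, and meets $\Exc\beta$ nowhere else. By \eqref{e_reeb}, $H$ is not big. So Lemma \ref{l_classes}(1), with $V=X'$, shows that every point of $\Gamma$ lies on such a curve. On the union of the neighbourhoods \eqref{e_reeb} of these curves, the leaves are the fibres of a proper map $q$ onto a normal space $Z$. We have $\beta^{-1}(\Phi)=q^{-1}(q(\Gamma))$, and $\cO(mH)=q^*\mathcal L$ near this set, for some $m$ and some line bundle $\mathcal L$.

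The pull-back of $B'$ has degree less than two on each sphere of \eqref{e_reeb}, and multiplicity exactly one at each point over $\Gamma$. So a sphere has at most one point over $\Gamma$. Moreover, along a sequence of such spheres the other points of $B'$ cannot approach $\Gamma$, since the multiplicity at the limit would exceed one. Hence $\Gamma$ is open and closed in $\Supp B'\cap q^{-1}(q(\Gamma))$.

Over a small connected neighbourhood $Z'$ of $q(\Gamma)$, the set $\Supp B'$ therefore has an open and closed part $D$ with $D\cap q^{-1}(q(\Gamma))=\Gamma$. It is finite over $Z'$, of pure dimension $\dim Z'$, and $\beta(D)$ is as close to $P$ as we wish. The norm from $D$ of a generator of $mH$ at $P$ trivialises a power of $\mathcal L$. Take generators of the maximal ideal of $P$, and their characteristic polynomials for $D\to Z'$. The non-leading coefficients are functions on $Z'$ with common zero set $q(\Gamma)$. We pull these data back by $q$. They descend to a neighbourhood of $\Phi$ because $X$ is normal. \qed

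\section{Base point free theorem}

In this section we glue the local contractions and prove Theorem \ref{t_main1} for tame pairs. The regular curves form a constructible subset of the Chow variety of $X$. We first show that $H$ is positive in the directions in which they move.

\begin{lemma}\label{l_moving}
Let $Z^\circ$ be a $d$-dimensional irreducible locally closed subset of the Chow variety which parametrises regular curves, and let $V$ be the closure of their union.

Then $H^d\cdot A\cdot V>0$.
\end{lemma}

\begin{proof}
Let $q\colon U\to Z$ be the normalised family over the normalised closure of $Z^\circ$ in the Chow variety of $X'$, and let $p\colon U\to X'$ be the natural map. Let $L$ be ample on $Z$. Regular curves are pairwise disjoint, so $\beta\circ p$ is quasi-finite over $Z^\circ$. Hence $|mp^*A-q^*L|$ has no base points over $Z^\circ$, for $m$ large and divisible. Let $mD$ be a general member.

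On the general fibre, $\Theta_C+(p^*B'+D)|_{\tilde C}$ has degree two, since $H\cdot C=0$. Its coefficients are at most one, by Lemma \ref{l_lc}(2) and the generality of $D$. By Lemma \ref{l_family}, $p^*H-\frac1mq^*L$ is $\Q$-effective. As $p^*H$, $p^*A$ and $q^*L$ are nef, we get
\[
H^d\cdot A\cdot V\ge m^{-d}(q^*L)^d\cdot p^*A>0.\qedhere
\]
\end{proof}

\begin{theorem}\label{t_bpf}
Let $(\F,B)$ be tame and let $A$ be an ample $\Q$-divisor such that $H=K_\F+B+A$ is nef.

Then $H$ is semi-ample, and the fibres of the associated contraction are the classes.
\end{theorem}

\begin{proof}
Let $\Phi$ be a class and take $f\colon U\to\CC^N$ as in Proposition \ref{p_local}. By Lemma \ref{l_classes}(2), every class passing close to $\Phi$ is contained in $U$, and so is contracted by $f$. Thus, after shrinking, $f$ is a proper map to a ball and each fibre $\Gamma$ of its Stein factorisation is a union of classes.

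We claim that $\Gamma$ is a single class. We may assume that it is not a point. As $H$ is numerically trivial on $\Gamma$, the set $\Gamma\cap\Sigma$ is finite. By Lemma \ref{l_classes}(1), every other point of $\Gamma$ lies on a curve of $\cC$. By Lemma \ref{l_moving} with $d=1$, $\Gamma$ contains only finitely many regular curves. So $\Gamma$ is a finite disjoint union of closed classes, and the claim follows since $\Gamma$ is connected.

The Stein factorisations therefore glue to a map $\varphi\colon X\to Y$ onto a normal compact complex space, whose fibres are the classes. It is Hausdorff because the relation is closed. By Proposition \ref{p_local}, $H=\varphi^*H_Y$ for a $\Q$-line bundle $H_Y$. The space $Y$ is Moishezon, and so it is an algebraic space \cite{Art70}. By the Nakai--Moishezon criterion for proper algebraic spaces \cite[Theorem 3.11]{Kol90}, $H_Y$ is ample provided that $H_Y^d\cdot V>0$ for every irreducible $V\subset Y$ of dimension $d>0$.

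If $V\subset\varphi(\Sigma)$, this holds because $H$ is ample on $\Sigma$. Otherwise, the general fibre over $V$ is a point or a regular curve. In the first case, $H$ is big on the strict transform of $V$, by Lemma \ref{l_classes}(1). In the second case, the general fibres $C$ sweep out a subvariety $V'$, and Lemma \ref{l_moving} gives
\[
(H_Y^d\cdot V)(A\cdot C)=H^d\cdot A\cdot V'>0.\qedhere
\]
\end{proof}

\section{Flips and termination}

We now deduce Theorem \ref{t_main2} for tame pairs. The flip is a weighted blow-up of the base, with weights given by the vector field $\theta$.

\begin{proposition}\label{p_flip}
In the setting of Theorem \ref{t_bpf}, suppose that $H$ is big but not ample, and let $\varphi\colon X\to Y$ be its contraction.

Then $\mathcal R=\bigoplus_{m\ge0}\varphi_*\cO_X(\lfloor m(K_\F+B)\rfloor)$ is finitely generated and $X^+=\Proj\mathcal R$ is small over $Y$. The induced pair $(\F^+,B^+)$ is log canonical and tame, and $\Sigma(\F^+)$ has fewer connected components than $\Sigma(\F)$.
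\end{proposition}

\begin{proof}
Since $-(K_\F+B)$ is $\varphi$-ample, the negativity lemma \cite[Lemma 3.39]{KM98} shows that $\mathcal R$ is the algebra of the divisor $\varphi_*(K_\F+B)$ on $Y$. By \cite[Lemma 6.2]{KM98}, finite generation of such an algebra is an open condition, and its Proj is small. By faithful flatness, it suffices to consider the analytic stalk at a point $y$ whose fibre $\Phi$ is not a point.

Take $\theta$ as in Proposition \ref{p_local}(2), and let $D\sim-K_\F$ be its divisor of zeros. Up to passing to Veronese subalgebras, the stalk is $\bigoplus J_n$, where $J_n\subset\cO_{Y,y}$ consists of the functions vanishing to order at least $n$ along $D$. The flow of $\theta$ defines a circle action on $\cO_{Y,y}$. So the maximal ideal is generated by non-zero functions $h_i$ with $\theta h_i=-w_ih_i$.

Since $\theta=(-t+O(t^2))\partial_t$, a non-zero function $h$ with $\theta h=-wh$ vanishes to order exactly $w$ along each component of $D$. In particular $w_i\ge0$. Expanding a function as a power series in the $h_i$, we see that $J_n$ is generated by the monomials $\prod h_i^{k_i}$ with $\sum k_iw_i\ge n$. Hence $\bigoplus J_n$ is generated by the $h_i$, placed in degrees at most $w_i$.

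By the negativity lemma, as in \cite[Lemma 3.38]{KM98}, we have $a(E,\F^+,B^+)\ge a(E,\F,B)$ for all $E$, with strict inequality if the centre of $E$ on $Y$ lies in $\varphi(\Exc\varphi)$. So $(\F^+,B^+)$ is log canonical. Over a neighbourhood of $y$ we have $K_{\F^+}+B^+\sim_\Q cK_{\F^+}$, so $K_{\F^+}$ is $\Q$-Cartier there. Away from $\varphi(\Exc\varphi)$, we have $X^+\simeq X$. Thus the pair is tame.

By Lemma \ref{l_lc}(1) and the strict inequality, every point of $X^+$ over $\varphi(\Exc\varphi)$ is regular. Therefore $\Sigma(\F^+)\simeq\Sigma(\F)\setminus\Exc\varphi$. This set is compact, so it is a union of connected components of $\Sigma(\F)$. It is a proper subset, because $\Phi$ meets $\Sigma(\F)$.
\end{proof}

\begin{theorem}\label{t_mmp}
Theorem \ref{t_main2} holds for tame pairs, and each step of the MMP preserves tameness.
\end{theorem}

\begin{proof}
The cone theorem \cite[Theorem 1.2]{CS25a} states that, for a log canonical rank one pair with $K_\F$ $\Q$-Cartier,
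\[
\overline{\rm NE}(X)=\overline{\rm NE}(X)_{K_\F+B\ge0}+\sum\R_+[C_i],\qquad0<-(K_\F+B)\cdot C_i\le2\dim X.
\]
Pushing forward from $X'$, it holds for tame pairs. By the bound, for each ample $A$ only finitely many extremal rays are $(K_\F+B+A)$-negative. As usual, it follows that every negative extremal ray is cut out by a nef divisor $K_\F+B+A$, with $A$ an ample $\Q$-divisor. So (1), (2) and (3) follow from Theorem \ref{t_bpf} and Proposition \ref{p_flip}.

For (4), we use induction on the number of connected components of $\Sigma$. By Theorem \ref{t_bpf}, we may assume that $K_\F+B+A$ is pseudo-effective and not nef. Let $\lambda>1$ be the least number such that $K_\F+B+\lambda A$ is nef. It is rational by the cone theorem, and Proposition \ref{p_flip} applies to this divisor. By the negativity lemma, the step $X\dashrightarrow X^+$ preserves the section ring of $K_\F+B+A$. For a rational $\lambda'>1$ slightly smaller than $\lambda$, the divisor $A_1=(K_{\F^+}+B^++\lambda'A^+)/(\lambda'-1)$ is ample, and
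\[
K_{\F^+}+B^++A^+=(1-1/\lambda')(K_{\F^+}+B^++A_1).
\]
We conclude by induction.
\end{proof}

\section{Arbitrary log canonical foliated pairs}

It remains to show that all log canonical pairs are tame. We begin by constructing a crepant $\Q$-factorial model. The argument is a local form of generic semi-positivity (cf. \cite{CP19}), and it does not require a resolution of the singularities of $\F$.

\begin{proposition}\label{p_model}
Let $\F$ be a rank one foliation on a normal projective variety $X$, and let $B\ge0$ be an $\R$-divisor such that $K_\F+B$ is $\R$-Cartier.

Then there is a projective birational morphism $\pi\colon X_1\to X$, with $X_1$ $\Q$-factorial and klt, such that
\[
\pi^*(K_\F+B)=K_{\F_1}+B_1\qquad\text{and}\qquad B_1\ge E',
\]
where $E'$ is the sum of the non-invariant exceptional divisors.
\end{proposition}

\begin{proof}
Take a log resolution of $X$, with its reduced exceptional divisor as boundary. Run the usual log MMP over $X$ with scaling of an ample divisor. By \cite{BCHM10} and \cite[Theorem 2.3]{Fuj11}, after finitely many steps we reach a $\Q$-factorial dlt pair $(X_1,E)$ such that $K_{X_1}+E$ is a limit of movable divisors over $X$. Here $E$ is the reduced exceptional divisor.

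Put $N=K_{\F_1}+E'$. Write $E'-B_1=G_+-G_-$, with $G_\pm\ge0$ having no common components. Then $G_+$ is exceptional and $N\equiv G_+-G_-$ over $X$. Suppose that $G_+\ne0$. Let $k=\dim\pi(\Supp G_+)$ and let $\alpha=(\pi^*A)^k\cdot L^{\dim X-2-k}$, with $A$ ample on $X$ and $L$ ample on $X_1$. The Hodge index theorem gives $G_+^2\cdot\alpha<0$. So some component $S$ of $G_+$ satisfies $N\cdot S\cdot\alpha<0$. In particular, $N$ is not $\Q$-effective on $S$.

If $S$ is not invariant, then $K_{\F_1}+S$ is $\Q$-effective on $S$ by Lemma \ref{l_leading}, a contradiction. So $S$ is invariant. It is normal, and $N|_S$ is the sum of the canonical divisor of the restricted foliation and an effective divisor \cite[Proposition-Definition 3.7]{CS25a}. We have $\pi^*A\cdot S\cdot\alpha=0$ and $N\cdot S\cdot\alpha<0$, where $\alpha$ is a product of nef divisors. Under these conditions, bend and break \cite[Corollary 2.28]{Spi20} gives a rational curve $C$ through the general point of $S$, tangent to the foliation, with $\pi^*A\cdot C=0$.

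Let $U\to Z$ be the normalised family of these curves, so that $p\colon U\to S$ is birational. Write $p^*(K_{X_1}+E)=K_U+\Delta$ by adjunction. The coefficients of $\Delta$ are at most one. The curves $C$ are contracted by $\pi$ and cover a divisor, so $(K_{X_1}+E)\cdot C\ge0$. Thus $\deg\Delta|_{\tilde C}\ge2$.

We claim that $\Delta|_{\tilde C}\le\Theta_C+E'|_{\tilde C}$ for general $C$. This is clear over singular points, where $\Theta_C$ has coefficient at least one. Consider the chart $\DD\times T$ at a regular point of $C$, of index $r$. There $T$ is smooth and the preimage of $E-E'$ is a smooth divisor $\DD\times T_S$, because this is true at the general point of $C$. Leaves are disjoint, so the regular part of a general $C$ avoids any given subset of codimension two in $S$. Hence the index is constant along $\{0\}\times T_S$, which means that $G$ acts trivially on $T_S$. So $U$ and $S$ are locally $(\DD/G)\times T_S$, and $\Delta=(1-1/r)\{t^r=0\}+E'|_S$. This proves the claim.

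Now Lemma \ref{l_family}, with $D=p^*E'$, shows that $N$ is $\Q$-effective on $S$. This contradiction gives $G_+=0$.
\end{proof}

\begin{theorem}\label{t_tame}
Every log canonical foliated pair $(\F,B)$ of rank one on a normal projective variety $X$ is tame.
\end{theorem}

\begin{proof}
Take $X_1$ as in Proposition \ref{p_model}. The pair $(\F_1,0)$ is log canonical and $K_{\F_1}$ is $\Q$-Cartier. By Theorem \ref{t_mmp}, we may run a $K_{\F_1}$-MMP using only rays contracted over $X$. It ends with $\pi\colon X_2\to X$ such that $K_{\F_2}$ is $\Q$-Cartier and $\pi$-nef. We have $K_{\F_2}+B_2=\pi^*(K_\F+B)$, where $B_2\ge0$ and each exceptional component of $B_2$ has coefficient one.

Finite generation is local and is clear away from $\Supp B$. So fix $x\in\Supp B$ and let $\Gamma=\pi^{-1}(x)$.

\medskip

{\bf Step 1: the fibre.} Since $-B_2$ is $\pi$-nef and meets $\Gamma$, we have $\Gamma\subset\Supp B_2$ by \cite[Lemma 3.39]{KM98}. By Lemma \ref{l_lc}, each $y\in\Supp B_2$ is regular and $0<\mu_y(B_2)\le1$. In particular, a component of coefficient one is disjoint from all the others. As $\Gamma$ is connected and meets the strict transform of $B$, no exceptional component of $B_2$ meets $\Gamma$. After shrinking $X$, we may assume that $B_2$ is the strict transform of $B$. Its support is $\pi^{-1}(\Supp B)$.

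Let $V\subset\Gamma$ be a curve and let $\mu$ be the minimum of $\mu_y(B_2)$ on $V$. Then $(B_2+\mu K_{\F_2})\cdot V=(\mu-1)K_{\F_2}\cdot V\le0$, so the section of Lemma \ref{l_leading} has no zeros. Hence $\mu_y(B_2)$ has a constant value $\mu$ on $\Gamma$.

\medskip

{\bf Step 2: an affine structure along the leaves.} A generator of $-m(K_\F+B)$ at $x$ gives a section $\sigma$ of $-mK_{\F_2}$ with divisor $mB_2$. In a chart $\DD\times T$ at a point of $\Gamma$, write $\sigma=g\,\partial_t^{\otimes m}$. The function $g$ has $n=m\mu\le m$ zeros on each disc, and they all coincide if the disc meets the preimage of $\Gamma$. After translating $t$ by their barycentre, this preimage is $\{0\}\times\Gamma_T$. Let $R$ be the completion of $\cO_T$ along the ideal $I$ of $\Gamma_T$. The formal neighbourhood of $\{0\}\times\Gamma_T$ has structure sheaf $R[[t]]$, and $g$ is a unit times $t^n$ modulo $I$.

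We claim that there is a unique coordinate $t+\sum_{j\ge2}\xi_jt^j$, with $\xi_j\in R$, in which the coefficient of $\sigma$ is a polynomial of degree at most $n$ (cf. \cite{Kos84}). Give $t$ weight $1$ and $I$ weight $n+1$. Then $g=at^n$ up to terms of higher weight, with $a\in R$ a unit. Passing to the coordinate $t+\xi t^j$ changes the coefficient of $\sigma$ by
\[
a(mj-n)\,\xi\,t^{n+j-1}
\]
and by terms of higher weight. Since $mj-n\ne0$ for $j\ge2$, the terms of degree greater than $n$ can be removed one weight at a time, in exactly one way. This proves the claim.

It follows that the formal coordinates in which $\sigma$ has this form differ from one another by affine substitutions over $R$. So, for $f\in\cO_{X,x}$ and $k\ge1$, the expression $(\partial_t^kf)(dt)^{\otimes k}$ does not depend on the choice of such a coordinate $t$. It therefore defines a section of $kK_{\F_2}$ on the formal completion of $X_2$ along $\Gamma$.

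\medskip

{\bf Step 3: conclusion.} Let $y\in\Gamma$. The leaf through $y$ is not contained in $\Gamma$, because $\mu$ is finite. So one of the sections of Step 2 does not vanish at $y$. By the theorem on formal functions, $K_{\F_2}$ is semi-ample over a neighbourhood of $x$. Its relative ample model is isomorphic to $X$ away from $\Supp B$. By Step 1, it has no exceptional divisor over $\Supp B$. So it is small over $X$, and \cite[Lemma 6.2]{KM98} gives finite generation near $x$.
\end{proof}

This completes the proofs of Theorems \ref{t_main1} and \ref{t_main2}. We finish with the case of real coefficients.

\begin{corollary}\label{c_real}
Theorem \ref{t_main1} holds if $A$ and $B$ are $\R$-divisors and $K_\F+B$ is $\R$-Cartier.
\end{corollary}

\begin{proof}
Take $X_1$ as in Proposition \ref{p_model}. By Lemma \ref{l_lc}, $\Supp B_1$ consists of regular points. Let $D\ge0$ be supported in $\Supp B_1$. We claim that $(\F_1,D)$ is log canonical if and only if $\mu_x(D)\le1$ for all $x\in\Supp B_1$. By approximation from below, we may assume that $D$ is rational. One direction is Lemma \ref{l_lc}(2). Conversely, let $g$ be an equation of $mD$ in a chart, so that $\partial^ng$ is a unit for some $n\le m$. For a divisorial valuation $v$ over the chart we have $v(\partial)\le0$, because $\partial t$ is a unit. Hence
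\[
0=v(\partial^ng)\ge v(g)+nv(\partial)\ge m\big(v(D)+v(\partial)\big),
\]
as claimed.

The multiplicities $\mu_x$ of the components of $B_1$ are rational and, by semi-continuity, take finitely many values. So $B$ lies in a rational polytope $\Pi$ of log canonical boundaries on $X$. Fix an ample $\Q$-divisor $A_0$ such that $A-A_0$ is ample. By the cone theorem for the vertices of $\Pi$, only finitely many extremal rays are $(K_\F+\tilde B+A_0)$-negative for some $\tilde B\in\Pi$, and they are spanned by curves. Thus, for $\tilde B\in\Pi$ and $\tilde A$ near $A$, the nefness of $K_\F+\tilde B+\tilde A$ is given by finitely many rational linear inequalities. Therefore $K_\F+B+A$ is a convex combination of $\Q$-divisors to which Theorem \ref{t_main1} applies.
\end{proof}

\end{document}
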